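\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sn}[2]{\|#1\|_{(#2)}}
\newcommand{\dn}[2]{\|#1\|_{\langle #2\rangle}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Inn}{Inn}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
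\DeclareMathOperator{\dist}{dist}

\title{Endomorphisms and Diffeomorphisms\\ of Noncommutative Tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that every unital $*$-endomorphism of the smooth irrational rotation algebra $A_\theta^\infty$ is an automorphism unless $\theta$ is a quadratic irrational, and we determine for every irrational $\theta$ which maps on $K_1$ come from smooth endomorphisms. This answers a question of Mathai and Rosenberg. We also prove Elliott's conjecture that $\Aut(A_\theta^\infty)=\overline{\Inn}(A_\theta^\infty)\rtimes SL(2,\Z)$ for every irrational $\theta$. Both results have analogues for almost all noncommutative tori of higher dimension.
\end{abstract}

\noindent{\it 2020 Mathematics Subject Classification:} 46L87; 58B34; 46L40; 46L37

\section*{Introduction}

In their work on noncommutative sigma-models, Mathai and Rosenberg \cite{MR} observed that the irrational rotation $C^*$-algebra $A_\theta$ has a great many unital endomorphisms. By the Elliott--Evans theorem \cite{EE} and classification theory, every endomorphism of $K_1(A_\theta)\cong\Z^2$, even zero, is induced by one of them. They asked whether such non-invertible endomorphisms can be chosen smooth \cite[Remark~2.2]{MR}. The only smooth examples known, due to Kodaka \cite{Ko92,Ko94} and extended in \cite[Theorem~3.7]{MR}, require $\theta$ to be a quadratic irrational. That requirement was known to be necessary if one assumes that the image has finite $C^*$-index and a nontrivial relative commutant in $A_\theta$. There is a companion problem for automorphisms. Elliott \cite{El86} computed $\Aut(A_\theta^\infty)$ for Diophantine $\theta$, and Kodaka \cite{Ko90} showed that his description can fail for other $\theta$. Elliott then conjectured that every automorphism is, up to the action of $SL(2,\Z)$, a $C^\infty$ limit of inner ones; see \cite[Remarks~2.2 and~3.4]{MR}.

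Here we settle both problems. If $\theta$ is not quadratic, then \emph{every unital $*$-endomorphism of $A_\theta^\infty$ is an automorphism} (Theorem~\ref{thm:main}). Concretely, if $u$ and $v$ are any smooth unitaries with $uv=e^{2\pi i\theta}vu$, then every element of $A_\theta^\infty$ is a rapidly convergent Fourier series in $u$ and $v$. Smooth endomorphisms therefore induce just $SL(2,\Z)$ on $K_1$, whereas for quadratic $\theta$ they induce all integer matrices (Proposition~\ref{prop:example}). \emph{Elliott's conjecture holds for every irrational $\theta$}, and in dimension $n\ge3$ we describe all smooth endomorphisms for almost every value of the parameter (Corollary~\ref{cor:final}). The first result is an analogue of Dixmier's problem on endomorphisms of the Weyl algebra \cite{Di}. For simple quantum tori of Laurent polynomials it was proved by Richard \cite{Ri} (see also \cite{KL}), but there every invertible element is a monomial, which is far from true in $A_\theta^\infty$.

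Our starting point is an idea from Rosenberg's version of Levi-Civita's theorem \cite{Ro}. One should differentiate covariantly along arbitrary derivations, letting an inner derivation $\ad b$ act as left multiplication by $b$. Since the trace kills derivatives and commutators, inner derivations then make no essential contribution to curvature. We apply this to the coordinate derivations as seen through a smooth map. Inner corrections make the chain rule hold up to a small error, with a constant Jacobian matrix, and a curvature computation forces this matrix to have determinant $\pm1$. Further inner corrections remove the curvature altogether, and this gives Elliott's conjecture. Unlike \cite{Ro}, we cannot assume that approximately inner derivations are inner.

Some questions remain. In dimension $n\ge3$ we do not identify the exceptional null set of parameters. We also use the involution throughout, so we say nothing about endomorphisms that do not preserve it.

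\section{Smooth maps and connections}

We first fix notation. For $l\in\R^n$ we put $|l|=\max_j|l_j|$, and $O(R^{-\infty})$ means $O(R^{-k})$ for every $k$.

\begin{Definition}
Let $n\ge2$ and let $\Theta$ be a real skew-symmetric $n\times n$ matrix. The $C^*$-algebra $A_\Theta$ is universal for unitaries $U^l$, $l\in\Z^n$, with
\[
U^lU^{l'}=e^{\pi i\,l\cdot\Theta l'}U^{l+l'}.
\]
We put $U_j=U^{e_j}$, and for $n=2$ we write $A_\theta$, where $\theta=\Theta_{12}$. Unless stated otherwise, $\Theta$ is \emph{nondegenerate}: $\Theta l\notin\Z^n$ for $0\ne l\in\Z^n$. Then $A_\Theta$ is simple and has a unique tracial state $\tau$. Its weak closure $M$ in the trace representation is a II$_1$ factor, and the $U^l$ form an orthonormal basis of $L^2(M)$, whose norm we write as $\|\cdot\|_2$.

The gauge action $\gamma_t(U^l)=e^{2\pi i\,t\cdot l}U^l$ of $\T^n$ has generators $\partial_1,\dots,\partial_n$. Its smooth vectors are the series $x=\sum\hat x(l)U^l$ with rapidly decreasing coefficients. They form the Fr\'echet algebra $A_\Theta^\infty$, which is closed under holomorphic functional calculus. We put $\Lip(x)=\max_j\|\partial_jx\|$. A \emph{polynomial} is a finite series, its \emph{frequencies} are the $l$ with $\hat x(l)\ne0$, and its \emph{degree} is the largest value of $|l|$ among them.
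\end{Definition}

\begin{Definition}
A \emph{smooth map} is a unital $*$-homomorphism $\varphi\colon A_\Psi^\infty\to A_\Theta^\infty$, where $\Psi$ and $\Theta$ are nondegenerate and of the same size $n$. It does not increase spectral radii, so it extends to the $C^*$-algebras. The extension is injective and preserves $\tau$. We always write
\[
w_m=\varphi(U^m),\qquad \alpha_m(x)=w_m^*xw_m,\qquad N=\varphi(A_\Psi)''\subseteq M .
\]
Thus $\alpha$ is an action of $\Z^n$ on $A_\Theta$, and $N$ is a II$_1$ subfactor. By the Leibniz rule the derivatives of $w_m$ of order $r$ are $O((1+|m|)^r)$, so $\varphi$ is continuous in the Fr\'echet topology. We call $\varphi$ \emph{irreducible} if $N'\cap M=\C$.

For a smooth unitary $W$, the element $\kappa_j(W)=(2\pi i)^{-1}W^*\partial_jW$ is self-adjoint, and
\begin{equation}\label{eq:cocycle}
\kappa_j(w_{m+m'})=\alpha_{m'}\bigl(\kappa_j(w_m)\bigr)+\kappa_j(w_{m'}).
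\end{equation}
Hence there is a real $n\times n$ matrix $T$, the \emph{Jacobian} of $\varphi$, with $\tau(\kappa_j(w_m))=(Tm)_j$.
\end{Definition}

For a smooth projection $e$, let $\ch(e)$ be the skew-symmetric matrix of Chern numbers $\ch_{jk}(e)=(2\pi i)^{-1}\tau(e[\partial_je,\partial_ke])$. We will use the following facts from $K$-theory.

\begin{Theorem}[Connes, Elliott, Pimsner--Voiculescu, Rieffel]\label{thm:K}\leavevmode
\begin{enumerate}
\item The maps $e\mapsto\ch(e)$ and $W\mapsto\tau(\kappa_j(W))$ factor through homomorphisms on $K_0(A_\Theta)$ and $K_1(A_\Theta)$, respectively.
\item The trace maps $K_0(A_\theta)$ isomorphically onto $\Z+\theta\Z$, and $[U_1],[U_2]$ is a basis of $K_1(A_\theta)$. There is a smooth projection of each trace in $(\Z+\theta\Z)\cap[0,1]$. If $\tau(e)=r+s\theta$ with $r,s\in\Z$, then $|\ch_{12}(e)|=|s|$.
\item The group $K_0(A_\Theta)$ has a basis whose traces are the Pfaffians of the principal submatrices of $\Theta$ of even size, the empty one giving $1$.
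\end{enumerate}
\end{Theorem}

\begin{proof}
See \cite{Co} for (1), \cite{Co,PV,Rf81} for (2), and \cite{El84} for (3).
\end{proof}

In particular, when $n=2$ the Jacobian is the matrix of $\varphi$ on $K_1$.

\begin{Definition}\label{def:conn}
Let $b_1,\dots,b_n\in A_\Theta^\infty$ be skew-adjoint, and put $D_j=\partial_j+\ad b_j$. Following \cite{Ro}, we define the covariant derivative along $D_j$ on the free module of rank one by $\nabla_j\xi=\partial_j\xi+b_j\xi$. It satisfies $\nabla_j(x\xi)=(D_jx)\xi+x\nabla_j\xi$. The commutator $[\nabla_j,\nabla_k]$ is left multiplication by the \emph{curvature}
\[
F_{jk}=\partial_jb_k-\partial_kb_j+[b_j,b_k],
\]
and we have
\begin{equation}\label{eq:GB}
[D_j,D_k]=\ad F_{jk},\qquad \tau(F_{jk})=0 .
\end{equation}
\end{Definition}

The first part of the next result is the usual Chern--Weil argument. The second is the analysis of flat connections by Connes and Rieffel \cite{CR}, in the case that we need.

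\begin{Proposition}\label{prop:conn}
Keep the notation of Definition~\textup{\ref{def:conn}}.
\begin{enumerate}
\item For every smooth projection $f$, we have $2\pi i\,\ch_{jk}(f)=\tau(f[D_jf,D_kf])+\tau(fF_{jk})$.
\item If the $D_j$ commute, there is a smooth unitary $u$ with $D_j=\Ad u\circ\partial_j\circ\Ad u^*$ for all $j$.
\end{enumerate}
\end{Proposition}

\begin{proof}
(1) Since $f(D_jf)f=0$, the operator $[f\nabla_j,f\nabla_k]$ on $fA_\Theta^\infty$ is multiplication by $f[D_jf,D_kf]+fF_{jk}f$. Writing $f\nabla_j=f\partial_j+x_j$ with $x_j=fb_jf$, we find that it is also multiplication by
\[
f[\partial_jf,\partial_kf]+f(\partial_jx_k-\partial_kx_j)f+[x_j,x_k].
\]
Now take traces. As $(1-f)(\partial_jx_k)(1-f)=0$, we have $\tau(f\partial_jx_k)=\tau(\partial_jx_k)=0$.

(2) By \eqref{eq:GB}, $F_{jk}$ is a scalar of trace zero, so the skew-symmetric operators $\nabla_j$ commute. The operator $-\sum\nabla_j^2$ on $L^2(M)=\ell^2(\Z^n)$ is a symmetric first-order perturbation of $-\sum\partial_j^2$. It is therefore self-adjoint on the second Sobolev space and has compact resolvent. Its eigenvectors are smooth, because multiplication by $b_j$ preserves every Sobolev space. In one of its eigenspaces we find $u\ne0$ with $\nabla_ju=is_ju$, $s_j\in\R$, for all $j$. Then $\partial_j(u^*u)=(\nabla_ju)^*u+u^*\nabla_ju=0$. After rescaling, $u^*u=1$, so $u$ is unitary. Finally $u\,\partial_j(u^*)=b_j-is_j$, which gives the assertion.
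\end{proof}

\section{The inverse function theorem}

In this section we show that an irreducible smooth map behaves like a covering of degree $|\det T|$. We need to locate the frequencies of a long product of unitaries, and we do so by the exponential weights of Combes and Thomas \cite{CT}.

\begin{Lemma}\label{lem:prop}
Let $\mathcal F$ be a finite set of smooth unitaries. For $W\in\mathcal F$, suppose that $v(W)\in\R^n$ and $r(W)\ge0$ satisfy $\|\kappa_j(W)-v_j(W)\|\le r(W)$ for all $j$. Then every product $W_1\cdots W_k$ of $k\le R$ elements of $\mathcal F$ is within $O(R^{-\infty})$ in norm of a polynomial with frequencies in the cube
\[
\Bigl|l-\sum_i v(W_i)\Bigr|\le\sum_i r(W_i)+R^{2/3}.
\]
The estimate is uniform over all such products.
\end{Lemma}

\begin{proof}
Let $P_i$ be the part of $W_i$ with frequencies $|l|\le R^{1/2}$, and let $P=P_1\cdots P_k$. The differences $W_i-P_i$ and their derivatives are $O(R^{-\infty})$, so $\|P-W_1\cdots W_k\|=O(R^{-\infty})$. Fix $j$ and $s=\pm R^{-1/2}$, and let $\sigma$ be the automorphism $U^l\mapsto e^{sl_j}U^l$ of the algebra of polynomials. Since $|sl_j|\le1$ on the frequencies of $P_i$, Taylor's formula gives
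\[
\sigma(P_i)=W_i\bigl(1+s\kappa_j(W_i)\bigr)+O(1/R).
\]
For large $R$ we get $\|\sigma(P_i)\|\le1+sv_j(W_i)+|s|r(W_i)+O(1/R)$. Hence
\[
e^{sl_j}|\hat P(l)|\le\|\sigma(P)\|\le C\exp\Bigl(s\sum_iv_j(W_i)+|s|\sum_ir(W_i)\Bigr).
\]
If $l$ is outside the cube, a suitable choice of $j$ and of the sign of $s$ gives $|\hat P(l)|\le C\exp(-R^{1/6})$. As $P$ has only $O(R^{3n/2})$ frequencies, we may discard all these terms.
\end{proof}

The next proof is a dimension count, of the kind familiar from Gelfand--Kirillov dimension and from density theorems for frames \cite{RS}. For the dimension of modules over a II$_1$ factor, see \cite{Jo}.

\begin{Proposition}\label{prop:finite}
For any smooth map, the Jones index $[M:N]$ is finite, and every $\alpha$-invariant state of $A_\Theta$ extends to a normal state of $M$. If the map is irreducible, then for all $x\in A_\Theta$ the averages
\[
S_R(x)=(2R+1)^{-n}\sum_{|m|\le R}\alpha_m(x)
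\]
converge to $\tau(x)$ in the $C^*$-norm.
\end{Proposition}

\begin{proof}
Apply Lemma~\ref{lem:prop} to the unitaries $w_{\pm e_j}$, with $v=0$. We obtain a constant $K$ such that each $w_m$ with $|m|\le R$ is within $O(R^{-\infty})$ of a polynomial of degree at most $KR$.

Let $\psi$ be an invariant state, with GNS space $\mathcal H$ and cyclic vector $\xi$. By invariance, the formula $(x\xi)w_m=xw_m\xi$ defines unitaries on $\mathcal H$ that commute with $A_\Theta$. Let $Q$ be the von Neumann algebra they generate. The vector $\xi$ is separating for $Q$. Also $\psi\circ\varphi$ is a tracial state, hence equal to $\tau$. So $Q\cong N^{\mathrm{op}}$, and $\mathcal H$ is a right $N$-module.

Suppose that $\dim_N\mathcal H\ge d$ for an integer $d$. Then there are $\xi_1,\dots,\xi_d$ for which all the vectors $\xi_iw_m$ are orthonormal. Choose polynomials $x_i$ with $\|\xi_i-x_i\xi\|<1/4$. Then $\|\xi_iw_m-x_iw_m\xi\|<1/4$ for all $m$. For large $R$, each $\xi_iw_m$ with $|m|\le R$ is therefore within $1/2$ of the span of the $U^l\xi$ with $|l|\le(K+1)R$. Estimating the trace of the projection onto this span gives
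\[
\tfrac34\,d\,(2R+1)^n\le\bigl(2(K+1)R+1\bigr)^n .
\]
Thus $\dim_N\mathcal H<\infty$. For $\psi=\tau$ this says that $[M:N]<\infty$. For general $\psi$ it says that $Q'$ is a finite factor. The trace of $Q'$ must restrict to $\tau$ on $A_\Theta$, so the representation of $A_\Theta$ on $\mathcal H$ extends normally to $M$, and $\psi$ is normal.

The density of $\psi$ is $\alpha$-invariant, so its spectral projections lie in $N'\cap M$. In the irreducible case this forces $\psi=\tau$. For any states $\psi_R$, every weak-$*$ limit point of $\psi_R\circ S_R$ is invariant, and so equals $\tau$. This gives norm convergence for self-adjoint $x$, and hence for all $x$.
\end{proof}

We can now prove the main result of this section. Its first part treats the logarithmic derivative much as in the theory of the degree of a quasiperiodic cocycle \cite{Fr,Kr}.

\begin{Theorem}\label{thm:IFT}
Let $\varphi\colon A_\Psi^\infty\to A_\Theta^\infty$ be an irreducible smooth map with Jacobian $T$.
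\begin{enumerate}
\item For every $\eps>0$ there are derivations $D_j=\partial_j+\ad b_j$ as in Definition~\textup{\ref{def:conn}} with
\[
\|D_jw_m-2\pi i(Tm)_jw_m\|\le\eps|m|\qquad\text{for all } m\in\Z^n.
\]
\item For every smooth projection $e$, we have $\ch(\varphi(e))=T\ch(e)T^t$.
\item We have $[M:N]=|\det T|$.
\item The trace-preserving conditional expectation $E\colon M\to N$ maps $A_\Theta^\infty$ onto $\varphi(A_\Psi^\infty)$.
\end{enumerate}
In particular, $\varphi$ is an isomorphism if and only if $|\det T|=1$.
\end{Theorem}

\begin{proof}
(1) Let $h_j$ be the average of $\kappa_j(w_{m'})$ over $|m'|\le R$, and put $b_j=2\pi ih_j$. The right side of \eqref{eq:cocycle} is symmetric in $m$ and $m'$. Averaging this symmetry over $m'$ gives
\begin{equation}\label{eq:avg}
S_R\bigl(\kappa_j(w_m)\bigr)=\kappa_j(w_m)+\alpha_m(h_j)-h_j=(2\pi i)^{-1}w_m^*D_jw_m .
\end{equation}
The function $m\mapsto S_R(\kappa_j(w_m))-(Tm)_j$ again satisfies the cocycle identity \eqref{eq:cocycle}. Its norm at $m$ is thus at most $n|m|$ times its largest norm at $e_1,\dots,e_n$, which tends to $0$ as $R\to\infty$ by Proposition~\ref{prop:finite}.

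(2) The projections $f_t=\varphi(\gamma_te)$ all have the same Chern numbers, and $\int_{\T^n}f_t\,dt=\tau(e)1$. Integrate Proposition~\ref{prop:conn}(1) over $t$. The curvature, however large it may be, contributes $\tau(e)\tau(F_{jk})=0$. So
\[
2\pi i\,\ch_{jk}(\varphi(e))=\int_{\T^n}\tau\bigl(f_t[D_jf_t,D_kf_t]\bigr)\,dt .
\]
By (1), $D_jf_t$ differs in norm from $\sum_pT_{jp}\varphi(\gamma_t\partial_pe)$ by at most $\eps\sum_m|m||\hat e(m)|$. Let $\eps\to0$.

(3) By (1) and \eqref{eq:avg}, $\|\kappa_j(w_m)-(Tm)_j\|=o(|m|)$. Given $\eps>0$, choose an integer $L$ such that this norm is at most $\eps L/2$ whenever $|m|\le L$. Each $m$ with $|m|\le R$ is a sum of at most $\lceil R/L\rceil$ integer vectors of size at most $L$. Lemma~\ref{lem:prop} then yields, for each fixed $\eps>0$:
\begin{equation}\label{eq:loc}
\parbox{0.8\textwidth}{if $|m|\le R$, then $w_m$ is within $O(R^{-\infty})$ of a polynomial whose frequencies satisfy $|l-Tm|\le\eps R$.}
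\end{equation}

As a right $N$-module, $L^2(M)\cong\bigoplus_{i=1}^dp_iL^2(N)$ for projections $p_i\in N$. Let $\eta_i\in L^2(M)$ correspond to $p_i$. Then $\sum_i\|\eta_i\|_2^2=[M:N]$, and the vectors $\eta_iw_m$ form a Parseval frame. So if $P_X$ is the projection onto the frequencies in a finite set $X\subset\Z^n$, then
\begin{equation}\label{eq:count}
\#X=\sum_{i,m}\|P_X(\eta_iw_m)\|_2^2 .
\end{equation}
Choose polynomials $x_i$ with $\|\eta_i-x_i\|_2\le\eps$.

First let $X$ be the set of lattice points within $2\eps R$ of $T[-R,R]^n$. By \eqref{eq:loc}, each term of \eqref{eq:count} with $|m|\le R$ is at least $\|\eta_i\|_2^2-(\eps+o(1))^2$. Divide by $(2R)^n$, and let $R\to\infty$ and then $\eps\to0$. We get $[M:N]\le|\det T|$. In particular $T$ is invertible.

Next let $X=\Z^n\cap T[-R,R]^n$. The terms with $|m|\le(1+\eps)R$ contribute at most $[M:N](2(1+\eps)R+1)^n$. For the other terms, the distance from $Tm$ to $X$ is at least a fixed multiple of $\eps|m|$. So \eqref{eq:loc}, used with $|m|$ in place of $R$ and with a smaller $\eps$, gives $\|P_X(x_iw_m)\|_2=O(|m|^{-\infty})$. Since the $w_m^*$ are orthonormal, we also have
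\[
\sum_m\|P_X((\eta_i-x_i)w_m)\|_2^2=\sum_{l\in X}\sum_m|\langle U^{-l}(\eta_i-x_i),w_m^*\rangle|^2\le\eps^2\,\#X .
\]
These other terms therefore contribute at most $2d\eps^2\,\#X+o(1)$. Passing to the limit as before gives $|\det T|\le[M:N]$.

(4) Let $x\in A_\Theta^\infty$. Since $T$ is invertible, \eqref{eq:loc} shows that $w_m$ is within $O(|m|^{-\infty})$ of a polynomial with frequencies $|l|\ge c|m|$, for some $c>0$. So the coefficients of $E(x)=\sum_m\tau(w_m^*x)w_m$ decrease rapidly.

The last assertion follows from (3) and (4), because $[M:N]=1$ means that $E$ is the identity.
\end{proof}

\begin{Corollary}\label{cor:irr}
Suppose that the Pfaffians in Theorem~\textup{\ref{thm:K}(3)} are linearly independent over $\mathbb Q$, as is automatic for $n=2$. Then every irreducible smooth map $\varphi\colon A_\Theta^\infty\to A_\Theta^\infty$ is an automorphism. Its Jacobian lies in $SL(2,\Z)$ if $n=2$, and is $\pm1$ if $n\ge3$.
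\end{Corollary}

\begin{proof}
The trace is injective on $K_0$, so $\varphi$ acts trivially there. Thus $T\ch(e)T^t=\ch(e)$ for all $e$. By Theorem~\ref{thm:K}(2), the matrices $\ch(e)$ of projections in the subalgebras $C^*(U_j,U_k)$ span the skew-symmetric matrices. So $\bigwedge^2T=1$. For $n=2$ this says $\det T=1$. For $n\ge3$ it implies that $T$ preserves every plane, hence every line, and so $T=\pm1$. Now apply Theorem~\ref{thm:IFT}.
\end{proof}

For automorphisms of $A_\theta^\infty$, the equality $\det T=1$ goes back to \cite{CEGJ}.

\section{Endomorphisms}

It remains to prove irreducibility. If a projection $p\in A_\theta$ commutes with the image of an endomorphism, then multiplication by $\tau(p)$ preserves $\Z+\theta\Z$, and so $p$ is trivial or $\theta$ is quadratic. Our difficulty is that $p$ is only known to lie in $M$, where all traces occur. We will recover enough $K$-theory by cutting $p$ down with very small projections.

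Take $0<\theta<1$, with continued fraction $[0;a_1,a_2,\dots]$ and denominators $q_k$. For $k\ge1$ put $\beta_k=\dist(q_k\theta,\Z)$. Recall that $\beta_k\equiv(-1)^kq_k\theta \pmod 1$, that $\beta_k,\beta_{k+1}$ is a basis of $\Z+\theta\Z$, and that
\begin{equation}\label{eq:cf}
q_{k+1}\beta_k+q_k\beta_{k+1}=1,\qquad \frac1{2q_{k+1}}<\beta_k<\frac1{q_{k+1}},\qquad \frac{\beta_{k+1}}{\beta_k}=[0;a_{k+2},a_{k+3},\dots].
\end{equation}
Moreover $\dist(j\theta,\Z)\ge\beta_k$ for $0<|j|<q_{k+1}$.

\begin{Lemma}\label{lem:sieve}
There is an absolute constant $C$ such that, for $q=q_{k+1}$, all integers $K\ge1$ and all $x\in A_\theta^\infty$,
\[
\|x\|\le C\Bigl(\frac{\Lip(x)}{Kq}+K\sqrt q\,\|x\|_2\Bigr).
\]
\end{Lemma}

\begin{proof}
Put $L=Kq$. Averaging $\gamma_t(x)$ against a Jackson kernel gives a polynomial $y$ of degree at most $L$ with $\|x-y\|\le C\Lip(x)/L$ and $\|y\|_2\le\|x\|_2$. Write $y=\sum_{|l|\le L}y_l(U_1)U_2^l$, where we regard functions of $U_1$ as functions on $\R/\Z$.

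Represent $A_\theta$ faithfully on $\ell^2(\Z)$, with $U_1$ acting as multiplication by $e^{2\pi ij\theta}$ and $U_2$ as the shift. Then $y$ is a band matrix, with the numbers $y_l(j\theta)$ in row $j$. Partition $\Z$ into intervals $I$ of length $L$. The rows in one interval involve only the columns in three intervals. Bounding the norm of each strip by its Hilbert--Schmidt norm, we get
\[
\|y\|^2\le3\sup_I\sum_l\sum_{j\in I}|y_l(j\theta)|^2 .
\]
The large sieve inequality \cite{MV} says that $\sum_i|h(t_i)|^2\le(2L+1+\delta^{-1})\|h\|_2^2$ if $h$ has degree at most $L$ and the points $t_i\in\R/\Z$ are $\delta$-separated. Each $I$ consists of $K$ runs of $q$ consecutive integers, and on each run the points $j\theta$ are $(2q)^{-1}$-separated. Hence $\|y\|^2\le15K^2q\|y\|_2^2$.
\end{proof}

\begin{Theorem}\label{thm:main}
If $\theta$ is irrational and not quadratic, then every unital $*$-endomorphism of $A_\theta^\infty$ is an automorphism.
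\end{Theorem}

\begin{proof}
Let $\varphi$ be an endomorphism that is not an automorphism. By Corollary~\ref{cor:irr} there is a projection $p\in N'\cap M$ with trace $\lambda\in(0,1)$. We will show that $\theta$ is quadratic. The constants $C_0$, $C_1$ and $K$ below depend only on $\varphi$.

We begin with the Powers--Rieffel projections \cite{Rf81}. Fix a smooth function $h\ge0$ on $\R$, supported in $[0,2]$, with $h(s)^2+h(s+1)^2=1$ for $0\le s\le1$. For large $k$, put $\beta=\beta_k$ and $q=q_{k+1}$, and define functions on $\R/\Z$ by
\[
h_0(s)=h(s/\beta)^2,\qquad h_1(s)=h(s/\beta)\,h(s/\beta-1),\qquad 0\le s<1 .
\]
Choose $W=U_2^{\pm q_k}$ so that $\Ad W$ sends a function $y(s)$ of $U_1$ to $y(s-\beta)$. Then
\[
e=h_1(U_1)W+h_0(U_1)+W^*h_1(U_1)
\]
is a projection of trace $\beta$. The Fourier coefficients of $h_i$ have the form $\beta G_i(\beta l)$ for fixed Schwartz functions $G_i$. So $\sum_m|m||\hat e(m)|=O(\beta^{-1}+q_k)=O(q)$. As $\Lip(w_m)=O(|m|)$, the projections $f_t=\varphi(\gamma_te)$ satisfy $\Lip(f_t)\le C_0q$.

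Let $\eps>0$. Choose a Fej\'er mean $x$ of $p$ with $\|x-p\|_2\le\eps$. It is a polynomial, independent of $k$, with $0\le x\le1$. Since $\int f_t\,dt=\beta1$, we have
\[
\int_{\T^2}\|(x-p)f_t\|_2^2\,dt=\beta\|x-p\|_2^2 .
\]
So some $f=f_t$ satisfies $\|(x-p)f\|_2\le\eps\sqrt\beta$. The product $pf$ is a projection. Its trace is $\lambda\beta$, because $\tau(p\varphi(\cdot))$ is a positive trace on $A_\theta$ of mass $\lambda$. Put $y=fxf$. For all large $k$,
\[
0\le y\le f,\qquad \Lip(y)\le3C_0q,\qquad\|y-pf\|_2\le\eps\sqrt\beta,\qquad\|y-y^2\|_2\le3\eps\sqrt\beta .
\]
Since $q\beta<1$, Lemma~\ref{lem:sieve} gives $\|y-y^2\|\le C(9C_0/K+3K\eps)$. Fix $K$ so large that this is at most $3/16$ for all small $\eps$. Then the spectrum of $y$ lies in $[0,\frac14]\cup[\frac34,1]$.

Let $g\le f$ be the spectral projection of $y$ for $[\frac34,1]$. The Cauchy integral over $|z-1|=\frac12$ shows that $g$ is smooth, with $\Lip(g)\le8\Lip(y)$. Thus
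\[
|\ch_{12}(g)|\le\pi^{-1}\Lip(g)^2\,\tau(g)\le C_1q^2\beta\le C_1q .
\]
By functional calculus, $\|g-y\|_2\le\frac43\|y-y^2\|_2$. So $\|g-pf\|_2\le5\eps\sqrt\beta$, and
\begin{equation}\label{eq:trace}
|\tau(g)-\lambda\beta|=|\tau(f(g-pf))|\le5\eps\beta .
\end{equation}

Now write $\tau(g)=r\beta_k+s\beta_{k+1}$ with $r,s\in\Z$. By Theorem~\ref{thm:K}(2), $|rq_k-sq|=|\ch_{12}(g)|\le C_1q$. By \eqref{eq:cf},
\[
s=q_k\tau(g)-\beta(rq_k-sq).
\]
Hence $|s|\le1+C_1$, and then $|r|\le2+C_1$. These bounds do not depend on $\eps$ or $k$. Dividing \eqref{eq:trace} by $\beta$ gives
\[
\Bigl|\lambda-r-s\,\frac{\beta_{k+1}}{\beta_k}\Bigr|\le5\eps ,
\]
and $s\ne0$ once $5\eps<\min(\lambda,1-\lambda)$. For each small $\eps$ this holds for all large $k$. Therefore all limit points of the sequence $\beta_{k+1}/\beta_k$ lie in a finite set of numbers $(\lambda-r)/s$, none of which is $0$.

By \eqref{eq:cf}, the partial quotients $a_k$ are then bounded. On sequences with a given bound, the continued fraction map is a homeomorphism onto its image. So the shifts of the sequence $(a_k)$ have only finitely many limit sequences. Choose $\ell$ such that these are distinguished by their first $\ell$ terms. By compactness, for large $k$ the block $a_k,\dots,a_{k+\ell}$ begins one of the limit sequences, so $a_{k+\ell}$ is a fixed function of the preceding $\ell$ terms. Thus $(a_k)$ is eventually periodic, and $\theta$ is quadratic.
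\end{proof}

In higher dimensions we replace continued fractions by approximation with matrix algebras.

\begin{Definition}
For a rational skew-symmetric matrix $\Theta'$, put $\Lambda=\{l\in\Z^n:\Theta'l\in\Z^n\}$. We call $\Theta$ \emph{well approximable} if there is a sequence of such matrices $\Theta'$ and numbers $R\ge1$ for which $R^2\|\Theta-\Theta'\|\to0$ and every class in $\Z^n/\Lambda$ has a representative with $|l|\le R$.
\end{Definition}

\begin{Proposition}\label{prop:wa}
If $\Theta$ is nondegenerate and well approximable, then every smooth map $A_\Theta^\infty\to A_\Theta^\infty$ is irreducible.
\end{Proposition}

\begin{proof}
All limits are taken along the approximating sequence. Let $X$ be a set of representatives for $\Z^n/\Lambda$ of size $|l|\le R$. Let $\rho$ be an irreducible representation of $A_{\Theta'}$. The operators $\rho(U^l)$ are scalar for $l\in\Lambda$, so $\rho$ has finite dimension $d$. For $l\notin\Lambda$ they have trace zero. Hence $\#X=d^2$. We write $\tr$ for the normalized trace on $M_d(\C)$, and use the associated inner product.

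We first compare $A_\Theta$ with $M_d(\C)$ by tensoring with Weyl operators, a device familiar from the study of continuity in $\theta$ (compare \cite{HR}). On the Fock space of $\C^n$, let $\Omega$ be the vacuum, $A_j$ the annihilation operators, and $W(z)$ the Weyl operators. Thus
\[
W(z)W(z')=e^{i\operatorname{Im}(z\cdot\bar z')}W(z+z'),\qquad A_jW(z)\Omega=z_jW(z)\Omega .
\]
Put $s=\|\Theta-\Theta'\|$ and $z(l)=\sqrt s\,l-\frac{\pi i}{2\sqrt s}(\Theta-\Theta')l$. Then $\sigma(U^l)=\rho(U^l)\otimes W(z(l))$ defines a representation of $A_\Theta$. Let $P$ be the projection onto $\C^d\otimes\Omega$. The linear map $z$ has norm $O(\sqrt s)$, so $\|A_j\sigma(x)P\|\le C\sqrt s\,\Lip(x)$. Since $\sum A_j^*A_j\ge1-P$, a bound of the same form holds for $(1-P)\sigma(x)P$. The unital completely positive maps $\Phi_t(x)=P\sigma(\gamma_tx)P\in M_d(\C)$ therefore satisfy
\[
\|\Phi_t(xy)-\Phi_t(x)\Phi_t(y)\|\le C's\Lip(x)\Lip(y),\qquad\int_{\T^n}\tr\Phi_t(x)\,dt=\tau(x).
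\]
So they are multiplicative up to $o(1)$ on bounded elements with $\Lip=O(R)$, uniformly in $t$.

For $m,k\in X$, put $v_m=\Phi_t(w_m)$ and $\chi_m(k)=e^{2\pi i\,k\cdot\Theta'm}$. The $\chi_m$ are the distinct characters of $\Z^n/\Lambda$, and the contractions $v_m$ satisfy
\[
v_m^*v_m=1+o(1),\qquad \chi_m(k)\,v_k^*v_mv_k=v_m+o(1).
\]
Define operators on $M_d(\C)$ by $\Pi_m\xi=d^{-2}\sum_{k\in X}\overline{\chi_m(k)}\,v_k\xi v_k^*$. Then $v'_m=\Pi_m^*v_m$ equals $v_m+o(1)$. By Plancherel's theorem,
\[
\sum_m|\langle\xi,v'_m\rangle|^2\le\sum_m\|\Pi_m\xi\|_2^2\le\|\xi\|_2^2 .
\]
Thus the operator $G=\sum_m\langle\,\cdot\,,v'_m\rangle v'_m$ satisfies $0\le G\le1$ and $\Tr G=(1-o(1))d^2$, on a space of dimension $d^2$. It follows that for any operator $B$ on this space,
\begin{equation}\label{eq:frame}
d^{-2}\sum_{m\in X}\langle Bv_m,v_m\rangle=d^{-2}\Tr B+o(1)\|B\| .
\end{equation}

Fix a self-adjoint polynomial $x$ with $\tau(x)=0$, and let $y=\Phi_t(x)$. As $\Theta$ is nondegenerate, eventually no frequency of $x$ lies in $\Lambda$, and then $\tr y=0$. For $B=(\ad y)^*(\ad y)$ this gives $d^{-2}\Tr B=2\tr(y^2)$. Integrating \eqref{eq:frame} over $t$, we obtain
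\[
d^{-2}\sum_{m\in X}\|[x,w_m]\|_2^2=2\|x\|_2^2+o(1).
\]
If $x_0\in N'\cap M$ is self-adjoint of trace zero, the left side is at most $4\|x-x_0\|_2^2$. So $\|x\|_2^2\le2\|x-x_0\|_2^2$. Letting $x\to x_0$ in $L^2(M)$ gives $x_0=0$.
\end{proof}

\begin{Theorem}\label{thm:ae}
Let $n\ge3$. For almost every $\Theta$, every unital $*$-endomorphism of $A_\Theta^\infty$ is an automorphism with Jacobian $\pm1$.
\end{Theorem}

\begin{proof}
The Pfaffians are linearly independent polynomials in $\Theta$, so almost every $\Theta$ is nondegenerate and satisfies the hypothesis of Corollary~\ref{cor:irr}. By Proposition~\ref{prop:wa}, it suffices to show that almost every $\Theta$ is well approximable. We use the method of Dani \cite{Da}.

Let $G$ be the identity component of the orthogonal group of the form $x\cdot y$ on $\R^n\oplus\R^n$. It is a simple Lie group with finite center, and its integer points form a lattice $\Gamma$ \cite{BHC}. Put $g_R(x,y)=(Rx,y/R)$ and $u_\Theta(x,y)=(x-\Theta y,y)$. By Moore's theorem \cite{Mo}, the flow $g_R$ is ergodic on $G/\Gamma$. So almost every orbit accumulates at every point as $R\to\infty$. The products $hu_\Theta$, with $h\in G$ block lower triangular, parametrize an open subset of $G$, and $g_Rhg_R^{-1}$ converges as $R\to\infty$. By Fubini's theorem, the orbit of $u_\Theta\Gamma$ therefore accumulates at every point for almost every $\Theta$.

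For such $\Theta$ there are sequences $R\to\infty$ and $\gamma\in\Gamma$ with $g_Ru_\Theta\gamma\to1$. Let $B$ and $D$ be the upper right and lower right blocks of $\gamma$. Then
\[
R(B-\Theta D)\to0,\qquad D/R\to1,\qquad B^tD+D^tB=0 .
\]
So $\Theta'=BD^{-1}$ is rational and skew-symmetric, and $R^2(\Theta'-\Theta)\to0$. Also $\Lambda\supseteq D\Z^n$, so every class modulo $\Lambda$ meets $D[-\frac12,\frac12]^n$. This set eventually lies in $[-R,R]^n$.
\end{proof}

\section{Diffeomorphisms}

Let $\Aut(A_\Theta^\infty)$ be the group of $*$-automorphisms, with the topology of pointwise convergence in $A_\Theta^\infty$. Let $\overline{\Inn}(A_\Theta^\infty)$ be the closure of the automorphisms $\Ad u$ with $u$ a smooth unitary. To produce such unitaries from Proposition~\ref{prop:conn}(2), we first allow the $b_j$ in Definition~\ref{def:conn} to be divergent series.

\begin{Definition}
Put $\omega(l)=\dist(\Theta l,\Z^n)$. For a formal Fourier series $x$ and an integer $r\ge0$, let
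\[
\sn xr=\sum_l(1+|l|)^r|\hat x(l)|,\qquad\dn xr=\sum_l(1+|l|)^r\omega(l)|\hat x(l)| .
\]
The first family of norms defines $A_\Theta^\infty$. Let $\g$ be the space of series without constant term for which all the norms in the second family are finite.
\end{Definition}

We have $[U^l,U^{l'}]=2i\sin(\pi l\cdot\Theta l')\,U^{l+l'}$, and
\[
|\sin(\pi l\cdot\Theta l')|\le\pi n\min\bigl(|l|\,\omega(l'),\,|l'|\,\omega(l)\bigr),\qquad\omega(l+l')\le\omega(l)+\omega(l').
\]
Also $(1+|l+l'|)^{r-1}(|l|+|l'|)\le\bigl((1+|l|)+(1+|l'|)\bigr)^r$. So for $r\ge1$,
\begin{equation}\label{eq:tame}
\begin{split}
\sn{[b,x]}{r-1}&\le C\sum_{i=0}^r\binom ri\dn bi\sn x{r-i},\\
\dn{[b,x]}{r-1}&\le C\sum_{i=0}^r\binom ri\dn bi\dn x{r-i},
\end{split}
\end{equation}
where $C$ depends only on $n$. Thus $\g$ is a Lie algebra, and it acts faithfully on $A_\Theta^\infty$ by derivations.

Conversely, a continuous derivation $\delta$ with $\tau(U_k^*\delta U_k)=0$ for all $k$ is $\ad b$ for a unique $b\in\g$, which is skew-adjoint if $\delta$ is a $*$-derivation. This is the decomposition of Bratteli, Elliott and Jorgensen \cite{BEJ}, and we recall the reason. The component of $\delta$ of degree $0$ for the gauge action vanishes by hypothesis. Its component of degree $l\ne0$ is a cocycle of $\Z^n$ with values in a nontrivial character, hence a coboundary $\hat b(l)\ad U^l$. The coefficients of $\delta U_k$ have modulus $2|\hat b(l)\sin(\pi l\cdot\Theta e_k)|$, so $\omega(l)\hat b(l)$ decreases rapidly.

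We use forms with coefficients in $\g$, with the graded bracket and the differential $d=\sum dt_j\wedge\partial_j$. The norm of a form is the sum of the norms of its components. The curvature of a $1$-form $b$ is $F(b)=db+\frac12[b,b]$. The derivations $\partial_j+\ad b_j$ commute exactly when $F(b)=0$. We call a form \emph{smooth} if its components lie in $A_\Theta^\infty$.

\begin{Lemma}\label{lem:flat}
For each $s\ge1$ there are $\eps_s,C_s>0$ with the following property. Let $\mu$ be a skew-adjoint $\g$-valued $1$-form with $\dn\mu s\le\eps_s$ and with smooth curvature. Then there is a skew-adjoint $\g$-valued $1$-form $\nu$ such that $F(\nu)=0$, $\nu-\mu$ is smooth, and $\dn\nu s\le C_s\dn\mu s$.
\end{Lemma}

\begin{proof}
We adapt Kuranishi's method \cite{Ku}. Let $\iota_j$ be contraction with the $j$th coordinate vector, and put $H=\sum_j\iota_j\partial_j\bigl(\sum_k\partial_k^2\bigr)^{-1}$. On series without constant term, $dH+Hd=1$. The operator $H$ gains one derivative in either family of norms, with a constant independent of $r$. We solve
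\begin{equation}\label{eq:kur}
\nu=dH\mu-\tfrac12H[\nu,\nu]
\end{equation}
by iteration, starting from $\nu_0=0$. By \eqref{eq:tame}, for small $\eps_s$ the right side is a contraction of the ball of radius $2\dn{dH\mu}s$ in the norm $\dn\cdot s$. So the iterates $\nu_i$, which are skew-adjoint, converge to a solution with $\dn\nu s\le C_s\dn\mu s$. For $r>s$ we have
\[
\dn{\nu_{i+1}}r\le\dn{dH\mu}r+C'\dn{\nu_i}0\dn{\nu_i}r+C'_r\dn{\nu_i}{r-1}^2 ,
\]
with $C'$ independent of $r$. We may assume that $C'\dn{\nu_i}0\le\frac12$. By induction on $r$, the iterates are bounded in every norm $\dn\cdot r$. By Fatou's lemma, $\nu$ has coefficients in $\g$.

From \eqref{eq:kur} and the Jacobi identity we get
\[
F(\nu)=\tfrac12Hd[\nu,\nu]=H[d\nu,\nu]=H[F(\nu),\nu].
\]
For small $\eps_s$, \eqref{eq:tame} then gives $\dn{F(\nu)}1\le\frac12\dn{F(\nu)}1$. So $F(\nu)=0$.

Finally, $\mu=dH\mu+HF(\mu)-\frac12H[\mu,\mu]$. Subtracting this from \eqref{eq:kur} shows that $a=\nu-\mu$ satisfies
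\[
a=-HF(\mu)-\tfrac12H[\mu+\nu,a].
\]
Regard this as a \emph{linear} equation for $a$, in which $\mu+\nu$ acts as a small derivation. Its iterates $a_i$, starting from $0$, converge to $a$ in $\dn\cdot1$ by the second estimate in \eqref{eq:tame}. They are smooth because $F(\mu)$ is. By the first estimate in \eqref{eq:tame}, they are bounded in $\sn\cdot1$, and for $r\ge2$,
\[
\sn{a_{i+1}}r\le\sn{HF(\mu)}r+\tfrac12\sn{a_i}r+C''_r\dn{\mu+\nu}r\sn{a_i}{r-1}.
\]
Again the smallness required does not depend on $r$. So the $a_i$ are bounded in every norm $\sn\cdot r$, and $a$ is smooth.
\end{proof}

\begin{Theorem}\label{thm:Elliott}
Let $\Theta$ be any nondegenerate matrix. An automorphism $\varphi$ of $A_\Theta^\infty$ lies in $\overline{\Inn}(A_\Theta^\infty)$ if and only if its Jacobian is the identity.
\end{Theorem}

\begin{proof}
The Jacobian is continuous in $\varphi$ and equals $1$ for inner automorphisms. Conversely, suppose that $T=1$. The commuting $*$-derivations $D_j=\varphi^{-1}\circ\partial_j\circ\varphi$ satisfy $\tau(U_k^*D_jU_k)=2\pi i\delta_{jk}$. So $D_j=\partial_j+\ad b_j$ for a skew-adjoint $\g$-valued $1$-form $b$ with $F(b)=0$.

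Fix $s\ge1$. Let $b'$ be the part of $b$ with frequencies in a large cube $|l|\le L$, and put $\mu=b-b'$. Then $\dn\mu s$ is as small as we wish, and
\[
F(\mu)=-db'-[b,b']+\tfrac12[b',b']
\]
is smooth by \eqref{eq:tame}. Take $\nu$ from Lemma~\ref{lem:flat}. The derivations $D'_j=\partial_j+\ad\nu_j$ commute, the form $\nu-b$ is smooth, and
\[
\varphi\circ D'_j\circ\varphi^{-1}=\partial_j+\ad\varphi(\nu_j-b_j).
\]
By Proposition~\ref{prop:conn}(2), the right side is $\Ad u\circ\partial_j\circ\Ad u^*$ for a smooth unitary $u$. So the unitaries $x_k=\varphi^{-1}(uU_ku^*)$ satisfy
\[
(\partial_j-2\pi i\delta_{jk})x_k=-[\nu_j,x_k].
\]
Write $x_k=z_kU_k+y_k$, where $y_k$ has no term of frequency $e_k$ and $|z_k|\le1$. Since $1+|l|\le3|l-e_k|$ for $l\ne e_k$, the last equation and \eqref{eq:tame} give
\[
\sn{y_k}s\le C'_s\dn\nu s\bigl(1+\sn{y_k}s\bigr).
\]
Hence $\sn{y_k}s\to0$ as $L\to\infty$, and then $|z_k|\to1$. Replacing $u$ by $uU^l$ multiplies each $x_k$ by $e^{2\pi i\,l\cdot\Theta e_k}$. By Kronecker's theorem, these $n$-tuples of phases are dense in $\T^n$. We can therefore make all the norms $\sn{x_k-U_k}s$ arbitrarily small.

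As $s$ was arbitrary and $\varphi$ is continuous, we obtain smooth unitaries $u_i$ with $u_iU_ku_i^*\to\varphi(U_k)$ in $A_\Theta^\infty$ for each $k$. By the Leibniz rule, the derivatives of $u_iU^mu_i^*$ of order $r$ are $O((1+|m|)^r)$ uniformly in $i$. So $\Ad u_i\to\varphi$ pointwise on $A_\Theta^\infty$.
\end{proof}

\begin{Corollary}\label{cor:final}\leavevmode
\begin{enumerate}
\item \textup{(Elliott's conjecture)} For every irrational $\theta$,
\[
\Aut(A_\theta^\infty)=\overline{\Inn}(A_\theta^\infty)\rtimes SL(2,\Z).
\]
If $\theta$ is not quadratic, this group contains all the unital $*$-endomorphisms.
\item For $n\ge3$ and almost every $\Theta$, the unital $*$-endomorphisms of $A_\Theta^\infty$ form the group $\overline{\Inn}(A_\Theta^\infty)\rtimes\{\pm1\}$, where $-1$ acts by $U^l\mapsto U^{-l}$.
\end{enumerate}
\end{Corollary}

\begin{proof}
Automorphisms are irreducible, so by Corollary~\ref{cor:irr} the action on $K_1$ maps $\Aut(A_\theta^\infty)$ into $SL(2,\Z)$. This homomorphism is split by the automorphisms $\sigma_g(U^l)=U^{gl}$, and Theorem~\ref{thm:Elliott} identifies its kernel. The rest of (1) is Theorem~\ref{thm:main}. Part (2) follows in the same way from Theorems~\ref{thm:ae} and~\ref{thm:Elliott}.
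\end{proof}

\section{An example}

We end with the quadratic case, where the behavior is entirely different. The construction is that of Kodaka \cite{Ko92,Ko94} and Mathai--Rosenberg \cite[Theorem~3.7]{MR}, who noted that it produces many maps on $K_1$. We only add that, with enough summands, it produces all of them.

Let $\theta$ be a quadratic irrational, and let $\mathcal O$ be the ring of real numbers $\lambda$ with $\lambda(\Z+\theta\Z)\subseteq\Z+\theta\Z$. It is an order in $\mathbb Q(\theta)$. Take $\lambda\in\mathcal O\cap(0,1)$ and a smooth projection $p$ of trace $\lambda$. By the classification of projective modules and their endomorphism algebras \cite{Co,CR,Rf83}, there is a $*$-isomorphism
\[
pA_\theta^\infty p\cong M_r(A_{\theta'}^\infty),\qquad\text{where}\quad\Z+\theta'\Z=\frac r\lambda(\Z+\theta\Z).
\]
Since $\lambda\theta\in\Z+\theta\Z$, we have $r\theta\equiv c\theta'\pmod1$ for some integer $c$. In $M_r(A_{\theta'}^\infty)$, with matrix units $E_{jk}$ indexed by $0,\dots,r-1$, put
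\[
u=\sum_{j=0}^{r-1}e^{2\pi ij\theta}U_1E_{jj},\qquad v=\sum_{j=0}^{r-2}E_{j+1,j}+U_2^cE_{0,r-1}.
\]
These are smooth unitaries with $uv=e^{2\pi i\theta}vu$, so they define a unital $*$-homomorphism $A_\theta^\infty\to pA_\theta^\infty p$. If $\lambda$ is a unit of $\mathcal O$, then $r=1$ and $c=\pm1$, and it is an isomorphism.

\begin{Proposition}\label{prop:example}
The matrices induced on $K_1(A_\theta)$ by unital $*$-endomorphisms of $A_\theta^\infty$ form $SL(2,\Z)$ if $\theta$ is not quadratic. If $\theta$ is quadratic, every matrix in $M_2(\Z)$ is induced by a non-surjective one.
\end{Proposition}

\begin{proof}
The first statement is contained in Corollary~\ref{cor:final}. For the second, Dirichlet's unit theorem gives a unit $\lambda\in\mathcal O$ with $0<\lambda<1/8$. Choose orthogonal smooth projections $p_1,\dots,p_8$ of trace $\lambda$, and let $p_0=1-\sum_{i\ge1}p_i$. We have unital maps $\varphi_i\colon A_\theta^\infty\to p_iA_\theta^\infty p_i$ as above. The projections $p_1,\dots,p_8$ are equivalent, so we may take $\varphi_1,\dots,\varphi_8$ to be conjugate isomorphisms onto full corners. They then induce the same matrix $T_1\in GL(2,\Z)$ on $K_1$. Let $T_0$ be the matrix induced by $\varphi_0$.

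For $g_1,\dots,g_8\in SL(2,\Z)$, the unital endomorphism
\[
\varphi=\varphi_0+\sum_{i=1}^8\varphi_i\circ\sigma_{g_i}
\]
induces $T_0+T_1\sum g_i$. It is not surjective, since its image commutes with $p_0$. An integer matrix with at most one nonzero entry is a sum of two elements of $SL(2,\Z)$, by the identities
\[
\begin{pmatrix}0&k\\0&0\end{pmatrix}=\begin{pmatrix}1&k\\0&1\end{pmatrix}+\begin{pmatrix}-1&0\\0&-1\end{pmatrix},\qquad
\begin{pmatrix}k&0\\0&0\end{pmatrix}=\begin{pmatrix}k&1\\-1&0\end{pmatrix}+\begin{pmatrix}0&-1\\1&0\end{pmatrix}
\]
and their analogues for the other two entries. So $\sum g_i$ can be any integer matrix.
\end{proof}

\begin{Remark}
Taking the zero matrix shows that irreducibility cannot be dropped from Theorem~\ref{thm:IFT}. It also settles the smooth form of an observation in \cite[Remark~2.2]{MR}. For every irrational $\theta$, the scalar $e^{2\pi i\theta}$ is the commutator of two unitaries in $A_\theta$ with trivial $K_1$-classes. These unitaries can be chosen smooth exactly when $\theta$ is quadratic.
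\end{Remark}

\end{document}
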